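\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[a4paper,margin=1in]{geometry}
\newcommand{\Cp}{\mathrm{Cap}}
\newcommand{\FDR}{\mathrm{FDR}}
\newcommand{\FDP}{\mathrm{FDP}}
\newcommand{\one}{\mathbf 1}
\newcommand{\Nul}{\mathcal N}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Error control for the Simes and Benjamini--Hochberg procedures\\ with arbitrarily many dependent $t$-tests}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
High-throughput studies routinely compute one $t$-statistic per feature, each with its own variance estimate, and pass the $p$-values to the Simes test or the Benjamini--Hochberg (BH) procedure. We ask how far dependence among $m$ features can inflate the resulting error rates. We assume only that the null errors are invariant under rotations of the sample, which covers Gaussian data with any correlation matrix. We first show that the size of the Simes test is at most $C\alpha\log(2+\min\{\nu,\log m\})$, where $\nu$ is the number of degrees of freedom and $C$ is absolute. Hence, at every sample size, the worst-case false discovery rate of BH at level $q$ is of order $q\log(1/q)$, uniformly in $m$ and in the dependence. We then identify the worst-case Simes inflation of the one-sample test with the weak type $(1,1)$ constant of a Hardy--Littlewood maximal operator. For two observations it equals $(11+\sqrt{61})/12$. Whether the factor $\log\nu$ can be removed is left open.
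\end{abstract}

\section{Introduction}

In a typical genomic or imaging experiment, the same linear model is fitted to thousands of features measured on a small number of subjects. Each feature has its own unknown variance, so each is tested with its own $t$-statistic. The $p$-values are then combined by the Simes test \cite{simes} or screened by the BH procedure \cite{bh}. Both methods are valid under independence and under certain forms of positive dependence \cite{by}. Features, however, may be correlated with either sign, and with few subjects their joint distribution cannot be estimated. It is therefore useful to know what can be guaranteed with no information about it.

For $p$-values with arbitrary joint distribution, the error rates can be inflated by a factor of order $\log m$, and no more \cite{hommel83,by}. This gives no protection as $m$ grows. Su \cite{su} called a model \emph{FDR consistent} if the false discovery rate (FDR) of BH tends to zero with the nominal level, uniformly over the model. He also showed that this follows from a bound, free of $m$, on the size of the Simes test applied to the true nulls.

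The case of $z$-tests has advanced quickly. BH can exceed its level for two-sided Gaussian tests \cite{dobriban}, by an unbounded factor as the level decreases \cite{lei}. The exact Simes inequality is known for several classes of covariance matrices and, for each fixed $m$, at small levels \cite{zhang}. Wei \cite{wei} proved that the two-sided Simes test has size at most $e\alpha$ under every correlation matrix, which gives FDR consistency when the variances are known. The discussion in one version of that preprint turns to separately studentized tests. It notes that the constant one is impossible for them and asks whether some absolute constant works for all $m$, all degrees of freedom and all correlation matrices. We know of no published bound for these tests that is free of $m$.

Two things stand in the way of extending the known arguments. First, the proof for $z$-tests rests on convexity, and the acceptance region of a $t$-test is not convex in the data. Second, a very small $p$-value forces the variance estimate of that feature to be atypically small, and this affects the variance estimates of all correlated features in a way that need not be monotone.

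We take a geometric route with two stages. In the first stage, we condition on the angles between the features. The reciprocal of the Simes $p$-value then becomes a Hardy--Littlewood maximal function on a sphere, evaluated at a uniformly distributed point. In the second stage, we bound that maximal function with only logarithmic dependence on the dimension. The main contributions are thus a Simes bound that is free of $m$ and needs no assumption on the dependence among features, FDR consistency of BH for $t$-tests at every sample size, and an exact description of the worst case. We do not obtain the absolute constant asked for in \cite{wei}: a factor $\log\nu$ remains.

Section 2 describes the model and the error bounds. Section 3 presents the maximal inequality behind them. Section 4 characterizes the worst case, and section 5 evaluates it for two observations. Section 6 discusses limitations. All proofs are in the appendix.

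\section{Overview of the error bounds}\label{overview}

Suppose that the $n\times m$ data matrix satisfies $Y=X\beta+\mathcal E$, where the fixed design $X$ has full column rank $n-\nu$ and $\nu\ge1$. For a fixed contrast $\mathbf c\ne0$, let $T_j$ be the usual $t$-statistic for $\mathbf c^\top\beta_j$, computed from the $j$th column alone. Let $P_j$ be its two-sided $p$-value for $\mathbf c^\top\beta_j=0$. We also allow all the tests to be one-sided, with null hypotheses $\mathbf c^\top\beta_j\le0$. The one-sample and pooled two-sample tests are special cases.

Write $\Nul$ for the set of true nulls, $m_0=|\Nul|\ge1$ and $\pi_0=m_0/m$. We assume that the columns of $\mathcal E_\Nul$ are almost surely nonzero and that
\begin{equation}\label{model}
\Gamma\mathcal E_\Nul\ \overset d=\ \mathcal E_\Nul\qquad\text{for every orthogonal $n\times n$ matrix }\Gamma .
\end{equation}
This is the left-spherical model \cite{dawid}, which also underlies rotation tests \cite{langsrud}. It holds if the rows of $\mathcal E_\Nul$ are independent $N(0,\Sigma)$ vectors, for any $\Sigma$ with positive diagonal, singular or not. It continues to hold if $\Sigma$ is random. It places no restriction on the lengths of the columns or the angles between them, and none at all on the non-null columns.

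\subsection{Testing the global null}

Let $P_{(1)}\le\dots\le P_{(m_0)}$ be the ordered null $p$-values and $S_0=\min_i m_0P_{(i)}/i$ their Simes combination. Put
\[
L(\nu,m)=\log\bigl(2+\min\{\nu,\log m\}\bigr).
\]
Our main result, proved in appendix \ref{app-simes}, is that there is an absolute constant $C_0\ge1/\log2$ such that, under (\ref{model}),
\begin{equation}\label{main}
\Pr(S_0\le\alpha)\le C_0\,L(\nu,m_0)\,\alpha\qquad\text{for all }\alpha>0 .
\end{equation}
The general penalty $\log m$ is thus replaced by the smaller of $\log\nu$ and $\log\log m$. A closed testing procedure built from Simes tests can err only if it rejects the intersection of the true nulls. So (\ref{main}) also bounds the familywise error rate of Hommel's procedure \cite{hommel88} and the failure probability of the associated simultaneous bounds on false discoveries \cite{gs}.

\subsection{False discovery rate}

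Now apply BH at level $q$ to all $m$ $p$-values, and let $\FDP$ be its false discovery proportion. Put $\bar q=C_0L(\nu,m_0)\pi_0q$. In appendix \ref{app-fdr}, we combine (\ref{main}) with Su's argument to show that, whenever $\bar q<1$,
\begin{equation}\label{fdr}
\Pr(\FDP\ge\delta)\le\bar q/\delta\quad(0<\delta\le1),\qquad \FDR\le\bar q\,\{1+\log(1/\bar q)\}.
\end{equation}
Hence BH with $t$-tests is FDR consistent at every sample size, uniformly in $m$, the dependence and the signals. The same holds with growing sample size provided that $q\log(2+\nu)\to0$. For fixed $\nu$, the order $q\log(1/q)$ cannot be improved under (\ref{model}). It is already attained by independent nulls when the non-null $p$-values may depend on them \cite{su,wei}.

\section{A maximal inequality for spherical caps}

Let $\sigma$ be the uniform probability on the unit sphere $\mathbb S^\nu\subset\mathbb R^{\nu+1}$. Write $\Cp(y,s)=\{x:\langle x,y\rangle\ge s\}$ and $v(s)=\sigma\{\Cp(y,s)\}$. In appendix \ref{app-max}, we show that for every probability measure $\mu$ on $\mathbb S^\nu$ and all $a>0$, $N\ge1$ and $\lambda>0$,
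\begin{equation}\label{max}
\sigma\bigl\{y:\ \mu\{\Cp(y,s)\}\ge\lambda v(s)\text{ for some $s$ with }a\le v(s)\le Na\bigr\}\le\frac{C\,L(\nu,N)}{\lambda},
\end{equation}
with $C$ absolute. The Simes thresholds range from $\alpha/m_0$ to $\alpha$, so we use (\ref{max}) with $N=m_0$.

\subsection{Relation to known bounds}

Inequalities of this kind go back to Stein and Str\"omberg \cite{ss}. They obtained a constant of order $\nu$ for balls in $\mathbb R^\nu$ and asked whether it can be made independent of the dimension. Spector and Stockdale \cite{spector} recently improved the order to $\sqrt\nu\log\nu$, through a bound of order $\log\nu$ for the heat maximal operator. For caps, the bounds in print that we know are of order $\nu^{3/2}$ \cite{knopf} and $\nu$ \cite{li}. These works compare a ball or cap pointwise with heat kernels or related kernels, which costs a power of $\nu$.

\subsection{Outline of the argument}

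We avoid the pointwise comparison. We replace caps by smoothed caps, an analogue of Stein's generalized spherical means \cite{stein}. When time is measured by the logarithm of the volume of the kernel, the smoothed averages solve a damped wave equation. Positivity of $\mu$ forces two differential inequalities on the solution. Together they give an energy estimate near the level $\lambda$, with an absolute constant.

A truncation of the solution therefore satisfies a heat equation with an integrable source, much as in the theory of equations with measure data \cite{bg}. We control its long time averages by the ergodic theorem, as in \cite{ss}, and its oscillations by dyadic chaining of Rademacher--Menshov type. The number of generations in the chain is $O\{L(\nu,N)\}$.

\section{The worst case}\label{worst}

The reduction to a maximal inequality loses nothing. For a probability measure $\mu$ that is invariant under $x\mapsto-x$, let
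\[
M\mu(y)=\sup_{0<s<1}\frac{\mu\{\Cp(y,s)\}}{v(s)},\qquad C^*_\nu=\sup_\mu\ \sup_{\lambda>0}\ \lambda\,\sigma\{M\mu>\lambda\}.
\]
Thus $C^*_\nu$ is the weak type $(1,1)$ constant of the centered maximal operator on real projective space of dimension $\nu$. In appendix \ref{app-worst}, we show that for the two-sided one-sample test with $n=\nu+1$ observations,
\begin{equation}\label{exact}
\sup\ \frac{\Pr(S_0\le\alpha)}{\alpha}=C^*_\nu\le C\log(2+\nu).
\end{equation}
The supremum is over $m_0$, over $\alpha\in(0,1)$ and over all error laws satisfying (\ref{model}). It does not change if each feature is required to be a sample of $n$ independent standard normal variables.

We also show there that $C^*_\nu$ is at least the corresponding constant for balls in $\mathbb R^\nu$. An absolute constant in (\ref{main}) over the whole model (\ref{model}) would therefore answer the question of Stein and Str\"omberg.

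\section{Studies with two observations per feature}

The identity (\ref{exact}) can be evaluated for the one-sample test with $n=2$. Projective space is then a circle, and $\pi P_j/2$ is the distance from the point representing feature $j$ to a uniformly distributed point. Melas \cite{melas} proved that the best weak type $(1,1)$ constant for the centered maximal operator on $L^1(\mathbb R)$ is $(11+\sqrt{61})/12$. In appendix \ref{app-two}, we transfer this to the circle and obtain
\begin{equation}\label{two}
C^*_1=\frac{11+\sqrt{61}}{12}\approx1.5675 .
\end{equation}
With duplicate measurements, the Simes test at level $\alpha/C^*_1$ is therefore valid at level $\alpha$ for any number of features and any dependence allowed by (\ref{model}). No smaller divisor works at all levels. For comparison, the harmonic correction for $m=20{,}000$ features is about $10.5$.

\section{Discussion}

We have shown that rotation invariance alone protects the Simes and BH procedures against an unlimited number of dependent $t$-tests. The price is logarithmic in the degrees of freedom, and for the one-sample test the exact price is a classical constant of harmonic analysis.

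We have not shown that the logarithm is needed. The question of \cite{wei} concerns jointly Gaussian rows, a smaller class than (\ref{model}), and joint normality may allow an argument that bypasses $C^*_\nu$. Our constant $C_0$ is also very large. Apart from (\ref{two}), the results describe orders of magnitude and should not be used for calibration.

Finally, the reduction requires that all features share one design and one contrast. It does not cover feature-specific missing values or covariates, and we have not treated $F$-tests with several numerator degrees of freedom.

\appendix
\section{Preliminaries}\label{app-pre}

Throughout, $C$ denotes an absolute constant that may change from line to line. Norms are taken with respect to $\sigma$, and $\|\cdot\|$ is the $L^2$ norm. The Laplacian $\Delta$ of $\mathbb S^\nu$ generates a self-adjoint, positivity preserving semigroup $e^{t\Delta}$ of contractions on every $L^p$. We use the Hopf--Dunford--Schwartz theorem \cite[VIII.7]{ds} in the following form: for $g\ge0$ and $\lambda>0$,
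\begin{equation}\label{hopf}
g^*=\sup_{t>0}\frac1t\int_0^te^{t'\Delta}g\,dt'\qquad\text{satisfies}\qquad\sigma\{g^*>\lambda\}\le C\|g\|_1/\lambda .
\end{equation}
Integration by parts gives $(b-\Delta)^{-1}g=\int_0^\infty e^{-bt}e^{t\Delta}g\,dt\le g^*/b$ for $b>0$.

Under $\sigma$, the variable $z=\langle x,y\rangle$ has density $f(z)\propto(1-z^2)^{(\nu-2)/2}$, which is log-concave for $\nu\ge2$. We use the fact that convolutions of log-concave functions on $\mathbb R$ are log-concave. In particular $v$ is log-concave.

\section{Proof of the maximal inequality}\label{app-max}

Fix $k=512$. For $\nu<16k^2$, inequality (\ref{max}) follows from the Vitali covering lemma, whose constant depends only on $\nu$. So assume $\nu\ge16k^2$, and put
\[
D=\nu+2k-2,\qquad D'=k(\nu+k-1)\le kD,\qquad s_0=k/\sqrt D\le1/4 .
\]
Replacing $\mu$ by $(\mu+\sigma)/2$ at most halves the ratios in (\ref{max}), so we may assume $\mu\ge\sigma/2$. For $0<s<1$ define
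\[
U(y,s)=\int(\langle x,y\rangle-s)_+^k\,\mu(dx),\qquad Z(s)=\int U\,d\sigma,\qquad B=U/Z .
\]
These functions are of class $C^{k-1}$, with $B\ge1/2$ and $\int B\,d\sigma=1$. The function $Z(s)=\int(z-s)_+^kf(z)\,dz$ is log-concave.

Let $s_0\le s_a<s_b<1$, $\Lambda=\log\{Z(s_a)/Z(s_b)\}$ and $\ell=\log(2+\min\{D,\Lambda\})$. In sections \ref{wave}--\ref{osc} we prove that
\begin{equation}\label{goal}
\sigma\Bigl\{\max_{s_a\le s\le s_b}B\ge\lambda\Bigr\}\le C\ell/\lambda .
\end{equation}
By increasing $s_b$ we may assume $\Lambda\ge32$. Section \ref{caps} deduces (\ref{max}).

\subsection{A damped wave equation}\label{wave}

For a function $g$ of $z=\langle x,y\rangle$ we have $\Delta g=(1-z^2)g''-\nu zg'$. Substituting $z=s+(z-s)$ in the coefficients gives
\begin{equation}\label{darboux}
\Delta U=(1-s^2)U_{ss}+DsU_s-D'U .
\end{equation}
Let $\kappa=-Z'/Z>0$. Integrating (\ref{darboux}) over the sphere,
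\begin{equation}\label{ode}
(1-s^2)(\kappa^2-\kappa')=Ds\kappa+D' .
\end{equation}
By the Cauchy--Schwarz inequality,
\begin{equation}\label{cs}
U_s^2\le\tfrac k{k-1}\,UU_{ss},
\end{equation}
and the same holds for $Z$. Together with log-concavity this gives $0\le\kappa'\le\kappa^2/k$.

Put $\eps^2=1/\{(1-s^2)\kappa^2\}$ and $\gamma=1+D'\eps^2$. Equation (\ref{ode}) implies $(1-s^2)\kappa\ge Ds$, so $D'\eps^2\le k/(Ds^2)\le1/k$ for $s\ge s_0$. Dividing (\ref{ode}) by $(1-s^2)\kappa^2$ then shows that
\begin{equation}\label{kappa}
Ds\le(1-s^2)\kappa\le2Ds,\qquad1\le\gamma\le1+1/k\qquad(s_0\le s<1).
\end{equation}

We use $u=\log Z(s)$ as time and write a dot for $\partial_u=-\kappa^{-1}\partial_s$. Time runs from $u(s_b)$ to $u(s_a)$, an interval of length $\Lambda$. Substituting $U=ZB$ in (\ref{darboux}) and using (\ref{ode}), we find
\begin{equation}\label{tele}
\ddot B+\gamma\dot B=\eps^2\Delta B,\qquad
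\partial_u\log\eps^2=\frac{2\kappa'}{\kappa^2}-\frac{2s}{(1-s^2)\kappa}\le\frac2k .
\end{equation}

Let $p$ solve $\dot p=\gamma p-1$ with $p=1$ at the final time. By (\ref{kappa}), $k/(k+1)\le p\le1$ and $|\dot p|\le1/k$. Define
\[
\tau=\dot B/B,\qquad\rho=1+\tau=-U_s/(\kappa U)>0,\qquad G=\eps^2|\nabla B|^2/B^2 .
\]
For every $C^2$ function $\theta$, it follows from (\ref{tele}) that $h=\theta(B)$ satisfies
\begin{equation}\label{chain}
\partial_u(h+p\dot h)=p\eps^2\Delta h+p\,\theta''(B)B^2(\tau^2-G).
\end{equation}

Positivity of $\mu$ gives three further facts:
\begin{equation}\label{facts}
G\le\rho^2,\qquad\dot\tau\ge-\rho^2/k,\qquad\int B\rho\,d\sigma=1\ \text{ and }\ \int B\rho^2\,d\sigma\le2 .
\end{equation}
For the first, note that $|\nabla_y\langle x,y\rangle|=\sqrt{1-z^2}\le\sqrt{1-s^2}$ on the support of the kernel. Hence $|\nabla U|\le-\sqrt{1-s^2}\,U_s=\rho U/\eps$. For the second, $\dot\tau=\kappa^{-2}(\log U)_{ss}+\rho\kappa'/\kappa^2$, where $\kappa'\ge0$ and $(\log U)_{ss}\ge-\kappa^2\rho^2/k$ by (\ref{cs}). For the third, $\int\dot B\,d\sigma=0$, and (\ref{cs}) gives $\int B\rho^2d\sigma\le\frac k{k-1}Z''/(\kappa^2Z)\le2$.

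\subsection{Energy near the level $\lambda$}\label{energy}

Let $\varphi=\varphi(B)=1/\cosh\{k^{-1}\log(B/\lambda)\}$ and $\zeta=B\varphi'/\varphi$, so that $0<\varphi\le1$ and $|\zeta|\le1/k$. Write $\iint$ for the integral with respect to $d\sigma\,du$. We will show that
\begin{equation}\label{en}
\iint B\varphi\,(\tau^2+G)\le C .
\end{equation}
The proof combines three identities.

First, define $\Phi$ by $\Phi''(b)=\varphi(b)/b$ and $\Phi(0)=\Phi'(0)=0$. Then $0\le\Phi'\le\pi k$ and $0\le\Phi(b)\le\pi kb$. Integrate (\ref{chain}) with $\theta=\Phi$. The boundary terms are bounded by (\ref{facts}), so
\begin{equation}\label{id1}
\iint pB\varphi\,(G-\tau^2)\le C .
\end{equation}

Second, differentiate $\frac12\int(\varphi/B)(\dot B^2+\eps^2|\nabla B|^2)\,d\sigma$ in time, use (\ref{tele}), and integrate by parts on the sphere. Since $(\varphi/B)'=-(1-\zeta)\varphi/B^2$, the derivative equals $-\int B\varphi\,Q_1\,d\sigma$, where
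\[
Q_1=\gamma\tau^2-\tfrac12(1-\zeta)\tau(G-\tau^2)-\tfrac12(\partial_u\log\eps^2)\,G .
\]
The differentiated quantity is nonnegative, and it is bounded by (\ref{facts}). Hence $\iint B\varphi Q_1\le C$. Adding $3/8$ times (\ref{id1}), and using the bounds on $\gamma$, $\zeta$, $p$ and $\partial_u\log\eps^2$, we obtain
\begin{equation}\label{id2}
\iint B\varphi\,Q\le C+\frac1k\iint B\varphi\,\bigl\{(1+|\tau|)|G-\tau^2|+G\bigr\},
\qquad Q=\tau^2+\Bigl(\frac38-\frac\tau2\Bigr)(G-\tau^2).
\end{equation}

By (\ref{facts}) we may write $G=\xi\rho^2$ with $0\le\xi\le1$. Then $G-\tau^2=\xi(2\tau+1)-(1-\xi)\tau^2$, and
\[
Q=(1-\xi)\tau^2\Bigl(\frac58+\frac\tau2\Bigr)+\xi\Bigl(\frac38+\frac\tau4\Bigr)\ge\frac{1+|\tau|}{16}\bigl\{(1-\xi)\tau^2+\xi\bigr\},
\]
because $\tau\ge-1$. Define
\[
A=(1+|\tau|)(1-\xi)\tau^2+\xi(1+|\tau|)^2,\qquad\mathcal A=\iint B\varphi A<\infty .
\]
We have $A\ge\max(\tau^2,G)$, and the expression in braces in (\ref{id2}) is at most $3A$. Moreover,
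\begin{equation}\label{AQ}
A\le64\,Q+\rho^2\one\{\tau>3\}.
\end{equation}

Third, by (\ref{facts}), almost everywhere,
\[
\partial_u\{B\varphi\,(\tau-1)_+\}\ge B\varphi\,\one\{\tau>1\}\bigl\{(1+\zeta)\tau(\tau-1)-\rho^2/k\bigr\}.
\]
For $\tau>3$ we have $\tau(\tau-1)\ge3\rho^2/8$, so the last factor is at least $\rho^2/4$. For $1<\tau\le3$ it is at least $-16/k$, and $A\ge1$ there. The integral of the left side is at most $\int B\rho\,d\sigma=1$. Therefore
\begin{equation}\label{id3}
\iint B\varphi\,\rho^2\one\{\tau>3\}\le4+64\mathcal A/k .
\end{equation}
Combining (\ref{id2}), (\ref{AQ}) and (\ref{id3}) gives $\mathcal A\le C+256\mathcal A/k=C+\mathcal A/2$. This proves (\ref{en}).

\subsection{Averages over blocks}\label{blocks}

We now change to the time $t=\int_{u(s_b)}^up\eps^2\,du$, which ranges over an interval $[0,T]$. Let $\omega=(1-s^2)/s^2$, an increasing function of time. By (\ref{kappa}),
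\begin{equation}\label{clock}
\frac{\omega}{4D^2}\le\eps^2\le\frac{\omega}{D^2},\qquad
\frac{1}{8D(1+\omega)}\le\frac{dt}{d\omega}\le\frac{1}{2D(1+\omega)} .
\end{equation}
If $\omega$ grows by a factor less than $4$ over $[0,T]$, we use $[0,T]$ as a single block. Otherwise we divide $[0,T]$ into blocks, over each of which $\omega$ grows by a factor in $[2,4)$.

For a block $I$, let $t_I,s_I,\omega_I$ be the values at its right endpoint, and put $\eta_I=\omega_I/D^2$. We claim that
\begin{equation}\label{block}
\eta_I/16\le\eps^2\le\eta_I\ \text{ on }I,\qquad\eta_I\le|I|\le\eta_I\min\{D,\Lambda\},\qquad t_I\le C\ell\,|I| .
\end{equation}
The bounds on $\eps^2$ and the upper bound on $|I|$ follow from (\ref{clock}) and the definition of $t$. If there is a single block, then $t_I=|I|\ge\eta_I\Lambda/32\ge\eta_I$. If there are several, then (\ref{clock}) gives
\[
|I|\ge\frac{\omega_I}{16D(1+\omega_I)},\qquad t_I\le\frac1{2D}\log\frac{s_b^2}{s_I^2}\le\frac{\log(1+\omega_I)}{2D}.
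\]
Since $1+\omega_I\le D/k^2$, we have $|I|\ge\eta_I$. If $\omega_I\le1$, then $t_I\le16|I|$. If $\omega_I>1$, then $t_I\le16|I|\log(s_b^2/s_I^2)$. Here $s_I^2\ge k^2/D$ and $\Lambda\ge\int_{s_I}^{s_b}\kappa\,ds\ge D(s_b^2-s_I^2)/2$, so $s_b^2/s_I^2\le\min\{D,1+\Lambda\}$. This proves (\ref{block}).

Let $W=B+p\dot B=B(1-p+p\rho)\ge0$. By (\ref{chain}), $W_t=\Delta B$. We can also write $W=B+\beta_0B_t$, where $\beta_0(t)=p^2\eps^2$ satisfies
\[
d\beta_0/dt=2\dot p+p\,\partial_u\log\eps^2\le1/2 .
\]
For $b>0$ put $\bar B=\int_0^Te^{-bt}B\,dt$. Integrate by parts twice in $t$ and discard nonnegative terms. This gives
\[
\Delta\bar B\ge-W(0)+b\int_0^Te^{-bt}W\,dt\ge-W(0)+\tfrac b2\bar B-b\,\beta_0(0)B(0).
\]
Take $b=1/t_I$. By (\ref{block}) applied to the first block, $b\beta_0(0)\le1$. Thus $(b/2-\Delta)\bar B\le g$, where $g=W(0)+B(0)$ is nonnegative, has integral $2$, and does not depend on $I$. By appendix \ref{app-pre}, $\bar B\le2t_Ig^*$. Hence, for every block,
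\begin{equation}\label{avg}
\frac1{|I|}\int_IB\,dt\le\frac{e\bar B}{|I|}\le C\ell\,g^* .
\end{equation}

\subsection{Oscillation within blocks}\label{osc}

Fix a smooth function $\theta$ with values in $[0,1]$ that vanishes on $[0,1/2]$ and equals one on $[1,\infty)$. Let $H=\theta(B/\lambda)$, so that $H\le2B/\lambda$. Put $\mathsf R=p\dot H$. By (\ref{chain}),
\begin{equation}\label{heat}
\partial_t(H+\mathsf R)=\Delta H+\Xi,\qquad\Xi=\eps^{-2}\theta''(B/\lambda)(B/\lambda)^2(\tau^2-G).
\end{equation}
The derivatives of $\theta$ vanish unless $\lambda/2\le B\le\lambda$, and $\varphi\ge1/2$ on that range. So (\ref{en}), with $dt=p\eps^2du$, yields
\begin{equation}\label{budget}
\int_0^T\bigl(\|\Xi\|_1+\|\nabla H\|^2+\eps^2\|H_t\|^2+\eps^{-2}\|\mathsf R\|^2\bigr)\,dt\le C/\lambda .
\end{equation}

Bisect each block $I$ repeatedly, stopping at the first generation whose intervals have length at most $\eta_I$. By (\ref{block}) there are at most $C\ell$ generations. Let $K$ be an interval that is bisected, and let $\delta$ be its length. Let $\chi_K$ equal $-1$ on its left half and $1$ on its right half, and let $w_K(t)=\mathrm{dist}(t,\partial K)/\delta$. The average of $H$ over either half of $K$ differs from its average over $K$ by $\pm d_K$, where $d_K=\delta^{-1}\int_K\chi_KH\,dt$. Since $w_K'=-\chi_K/\delta$, equation (\ref{heat}) gives $d_K=a_K+b_K$ with
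\begin{align*}
a_K&=(1-e^{\delta\Delta})d_K+\int_Kw_K\,\Delta e^{\delta\Delta}H\,dt-\frac1\delta\int_K\chi_K\,e^{\delta\Delta}\mathsf R\,dt,\\
b_K&=\int_Kw_K\,e^{\delta\Delta}\Xi\,dt .
\end{align*}
For an interval $K$ of the last generation, put $a_K=\int_K|H_t|\,dt$ and $b_K=0$. Telescoping, we have for $t\in I$
\begin{equation}\label{tel}
\Bigl|H(t)-\frac1{|I|}\int_IH\Bigr|\le\Bigl(C\ell\sum_Ka_K^2\Bigr)^{1/2}+\sum_K|b_K|,
\end{equation}
where the sums may be taken over all intervals in all blocks.

Each generation covers a block once, so (\ref{budget}) gives $\sum_K\|b_K\|_1\le C\ell/\lambda$. For a bisected interval, the Cauchy--Schwarz inequality gives
\[
\|a_K\|^2\le3\int_K\bigl(\delta^{-1}\|(1-e^{\delta\Delta})H\|^2+\delta\|\Delta e^{\delta\Delta}H\|^2+\delta^{-1}\|\mathsf R\|^2\bigr)\,dt .
\]
For every $x\ge0$, summation over the dyadic lengths $\delta$ in one block gives
\[
\sum_\delta\bigl\{\delta^{-1}(1-e^{-\delta x})^2+\delta x^2e^{-2\delta x}\bigr\}\le Cx,\qquad\sum_\delta\delta^{-1}\le2/\eta_I .
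\]
By the spectral theorem and (\ref{block}), the bisected intervals of $I$ therefore contribute at most $C\int_I(\|\nabla H\|^2+\eps^{-2}\|\mathsf R\|^2)\,dt$ to $\sum_K\|a_K\|^2$. The last generation contributes at most $\eta_I\int_I\|H_t\|^2dt\le16\int_I\eps^2\|H_t\|^2dt$. Summing over blocks and using (\ref{budget}), we get $\sum_K\|a_K\|^2\le C/\lambda$.

If $B(y,\cdot)$ reaches $\lambda$, then $H(y,\cdot)$ reaches one. By (\ref{avg}) and (\ref{tel}), at least one of the quantities
\[
C\ell\,g^*(y)/\lambda,\qquad\Bigl(C\ell\sum_Ka_K(y)^2\Bigr)^{1/2},\qquad\sum_K|b_K(y)|
\]
is then at least $1/3$. By (\ref{hopf}) and Markov's inequality, each of these events has measure at most $C\ell/\lambda$. This proves (\ref{goal}).

\subsection{Return to caps}\label{caps}

We have $2s_0\le1/2$ and $2s_0\sqrt\nu\to2k$, while $\sqrt\nu\,z$ is asymptotically standard normal. So $v(2s_0)\ge v_0$ for an absolute $v_0>0$. For $\lambda\le1/v_0$, inequality (\ref{max}) is trivial. For larger $\lambda$, only caps with $s\ge2s_0$ can occur in it.

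Let $r=f/v$ be the hazard function. Log-concavity of $f$ gives, for $s\ge0$,
\[
r\ge-\frac{f'}f=\frac{(\nu-2)s}{1-s^2},\qquad0\le r'=r\Bigl(r+\frac{f'}f\Bigr)\le r^2 .
\]
For $s\ge2s_0$ put $s^*=s-k/r(s)$. Since $D\le2(\nu-2)$, we have $k/r(s)\le k/(Ds_0)\le s_0$, so $s^*\ge s_0$. Log-concavity of $v$ gives $v(z)\le v(s)e^{-r(s)(z-s)}$ for all $z$. Consequently
\[
Z(s^*)=k\int_{s^*}^1(z-s^*)^{k-1}v(z)\,dz\le\frac{e^kk!\,v(s)}{r(s)^k},\qquad
U(y,s^*)\ge\frac{k^k\,\mu\{\Cp(y,s)\}}{r(s)^k},
\]
and so $\mu\{\Cp(y,s)\}/v(s)\le C\,B(y,s^*)$.

Finally, $1\le ds^*/ds\le k+1$, and $\kappa(s^*)\le\kappa(s)\le4r(s)$ by (\ref{kappa}). Thus
\[
\Bigl|\frac d{ds}\log Z(s^*)\Bigr|\le4(k+1)\Bigl|\frac d{ds}\log v(s)\Bigr| .
\]
As $v(s)$ ranges over a subinterval of $[a,Na]$, the points $s^*$ range over an interval with $\Lambda\le4(k+1)\log N$. Then $\ell\le CL(\nu,N)$, and (\ref{max}) follows from (\ref{goal}).

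\section{Testing}

\subsection{Justification of the Simes bound}\label{app-simes}

It suffices to consider $\alpha<1$. Let $\mathcal V$ be the orthogonal complement of $\{Xb:\mathbf c^\top b=0\}$ in $\mathbb R^n$. It has dimension $\nu+1$ and contains the unit vector $y_0$ in the direction of $X(X^\top X)^{-1}\mathbf c$. For $j\in\Nul$, let $x_j$ be the projection of $\mathcal E_j$ on $\mathcal V$, normalized to unit length. This is well defined almost surely by (\ref{model}). If $\mathbf c^\top\beta_j=0$, then
\[
T_j=\sqrt\nu\,z_j/\sqrt{1-z_j^2},\qquad z_j=\langle x_j,y_0\rangle .
\]
The two-sided $p$-value is $2v(|z_j|)$ and the one-sided $p$-value is $v(z_j)$. A negative value of $\mathbf c^\top\beta_j$ only increases the latter, so we may assume $\mathbf c^\top\beta_j=0$ for all $j\in\Nul$.

Let $\Gamma$ be an independent, uniformly distributed orthogonal transformation of $\mathcal V$, extended by the identity. By (\ref{model}), the family $(x_j)$ has the same law as $(\Gamma x_j)$. Also $\langle\Gamma x_j,y_0\rangle=\langle x_j,\Gamma^\top y_0\rangle$. So we may replace $y_0$ by a point $y\sim\sigma$ that is independent of $(x_j)$.

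Condition on $(x_j)$. For one-sided tests, let $\mu$ be the empirical measure of the $x_j$. The event $S_0\le\alpha$ says that for some $i$ at least $i$ null $p$-values are at most $i\alpha/m_0$. This implies
\[
\mu\{\Cp(y,s)\}\ge v(s)/\alpha\quad\text{for some $s$ with }\alpha/m_0\le v(s)\le\alpha .
\]
For two-sided tests, let $\mu$ be the empirical measure of the $2m_0$ points $\pm x_j$. The same inequality then holds with $\alpha/(2m_0)\le v(s)\le\alpha/2$. In both cases (\ref{max}), with $N=m_0$ and $\lambda=1/\alpha$, gives (\ref{main}) conditionally, and hence unconditionally.

\subsection{Extending to the false discovery rate}\label{app-fdr}

We follow \cite{su}. Suppose that BH makes $R$ rejections, of which $V\ge\delta R>0$ are false. Then $P_{(V)}\le qR/m$, so
\[
S_0\le\frac{m_0qR}{mV}\le\frac{\pi_0q}\delta .
\]
By (\ref{main}), $\Pr(\FDP\ge\delta)\le\min\{1,\bar q/\delta\}$. Integrating over $0<\delta\le1$ gives (\ref{fdr}).

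\subsection{Identification of the worst case}\label{app-worst}

For the two-sided one-sample test, $\mathcal V=\mathbb R^n$. With $\mu$ the empirical measure of the points $\pm x_j$, we have $\mu\{\Cp(y,s)\}/v(s)=\widehat F(t)/t$, where $t=2v(s)$ and $\widehat F$ is the empirical distribution function of the null $p$-values. So for $\alpha<1$,
\[
S_0\le\alpha\quad\Longleftrightarrow\quad M\mu(y)\ge1/\alpha .
\]
This shows that the supremum in (\ref{exact}) is at most $C^*_\nu$. Taking $a=1/N$ and letting $N\to\infty$ in (\ref{max}) gives $C^*_\nu\le C\log(2+\nu)$.

For the reverse inequality, fix unit vectors $x_1,\dots,x_{m_0}$ and put $\mathcal E_j=R_j\Gamma x_j$. Here $\Gamma$ is a uniformly distributed orthogonal matrix, and the $R_j$ are $\chi_n$ variables independent of it. This law satisfies (\ref{model}), and each column is $N(0,I_n)$. Moreover $\Pr(S_0\le\alpha)=\sigma\{M\mu\ge1/\alpha\}$. Hence the supremum in (\ref{exact}) is at least $\lambda\sigma\{M\mu>\lambda\}$ for every $\lambda>1$ and every symmetric empirical measure $\mu$. This also holds for $\lambda\le1$, because the supremum is at least one.

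Every symmetric probability measure $\mu$ is a weak limit of symmetric empirical measures $\mu_i$. Open and closed caps define the same maximal function, so $M\mu\le\liminf M\mu_i$ pointwise. Fatou's lemma now proves (\ref{exact}).

To compare with $\mathbb R^\nu$, take a compactly supported probability measure on a tangent space of $\mathbb S^\nu$. Contract it by a factor $\eta$, map it to the sphere by the exponential map, and symmetrize it. As $\eta\to0$, the rescaled distances and volumes converge to the Euclidean ones, uniformly on bounded sets. The same semicontinuity argument shows that the Euclidean weak type inequality holds with constant $C^*_\nu$.

\subsection{The constant for two observations}\label{app-two}

The last paragraph and the theorem of Melas \cite{melas} give $C^*_1\ge(11+\sqrt{61})/12$. Conversely, Melas's inequality extends from $L^1(\mathbb R)$ to finite measures by mollification and the semicontinuity just used. Regard a symmetric measure on $\mathbb S^1$ as a measure on a circle of length $\pi$. Lift it to a periodic measure on $\mathbb R$ and keep $J+2$ consecutive periods. On the middle $J$ periods, the maximal function of this measure dominates that of the circle. Therefore
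\[
C^*_1\le\frac{J+2}J\cdot\frac{11+\sqrt{61}}{12},
\]
and letting $J\to\infty$ proves (\ref{two}).

\end{document}
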